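# Almost-linear-time approximate counting for lattice spin systems based on coupled independent proposals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct and analyze a deterministic multi-level algorithm for the partition function $Z$ of a spin system with strong spatial mixing. On $n$ sites of $\mathbb Z^d$, $d\ge2$, it computes $\log Z$ within $\varepsilon$ at cost $n\exp(O(\log^{1-1/d}(n/\varepsilon)))$. This is almost linear in $n$ and smaller than every power of $1/\varepsilon$, whereas earlier algorithms lose a fixed power of $n/\varepsilon$. The levels are coupled by offering all of them the same independent proposal and the same uniform variables, much as in the multi-level method of Madrigal-Cianci, Nobile and Tempone. We show that (i) the level corrections have local, geometrically convergent expansions, (ii) the first $k$ terms can be evaluated exactly in time $\exp(O(k^{1-1/d}))$, and (iii) under the Exponential Time Hypothesis, the dependence on $\varepsilon$ is optimal up to the constant in the exponent. The almost-linear cost extends to all graphs of polynomial growth. As an application, the hard-square entropy can be computed within $2^{-k}$ in time $2^{O(\sqrt k)}$.

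## 1. Introduction

Sampling from a lattice spin system is well understood when correlations decay. Under strong spatial mixing, local Markov chains produce a sample on $n$ sites in $O(n\log n)$ steps [16]. Much less is known about the cost of computing the normalizing constant $Z$. The usual approach joins a tractable system to the target through levels with normalizing constants $Z_0,\dots,Z_n=Z$, writes

$$\log Z=\log Z_0+\sum_{\ell=1}^n Y_\ell,\qquad Y_\ell:=\log\frac{Z_\ell}{Z_{\ell-1}},\tag{1.1}$$

and estimates each term by Monte Carlo. An error $\varepsilon$ calls for about $n/\varepsilon^2$ samples per term, so the cost is of order $n^2/\varepsilon^2$ even if a sample costs $O(1)$. Simulated annealing [29] leads to the same order.

Recent works have gone below this cost. The work [2] obtains $\tilde O(n^{2-\delta}/\varepsilon^2)$ under strong spatial mixing on planar graphs of quadratic growth, and saves a factor $2^{c(\log n)^{1/d}}$ on $\mathbb Z^d$ and other graphs of polynomial growth. The work [12] turns perfect marginal samplers, such as that of [3], into counting algorithms of cost $\tilde O((n/\varepsilon)^{2-\delta})$. Deterministic methods based on correlation decay [30], zero-freeness [6, 26] or coupling independence [13, 28] spend a time $(n/\varepsilon)^c$ per vertex, with $c>0$ depending on the model. Similarly, the rigorous algorithms for the infinite-volume free energy in [18, 22, 27] take time polynomial or quasi-polynomial in $1/\varepsilon$.

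These results leave two questions open. Can counting be almost as cheap as sampling? Is a power of $1/\varepsilon$ necessary? To our knowledge, neither answer was known even for independent sets in subgraphs of the square lattice. We settle both for lattices and for graphs of polynomial growth, throughout the strong spatial mixing regime.

Our coupling of the levels resembles one that Madrigal-Cianci, Nobile and Tempone [21] developed for Bayesian inverse problems. They give the samplers of consecutive levels the same independent proposal and the same uniform variable, so that the difference between levels is governed by the rare event that their decisions disagree. We design a proposal for which these events are also local in space. We then compute their probabilities instead of simulating the chains.

The main contribution is Theorem 5.1, which bounds the cost on $\mathbb Z^d$ by

$$n\exp\!\big(O(\log^{1-1/d}(n/\varepsilon))\big)=n\,(n/\varepsilon)^{o(1)}.$$

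The weights may vary from site to site and may include hard constraints. Mixing is assumed only for the given system, and not along a path of temperatures. Theorem 5.2 gives a matching conditional lower bound on the dependence on $\varepsilon$.

Several ingredients have precedents. Feng and Yin [17] split the acceptance probability of a sequential proposal into local factors, at logarithmic radius, for distributed sampling. Olivieri and Picco [25] derived convergent expansions from mixing conditions by a different route. Truncating a logarithm and localizing its coefficients is the method of Barvinok [6] and Patel and Regts [26]. Our evaluation step uses the shifting technique of Baker [5] and the dissection of Arora [4]. Its closest predecessors are the subexponential algorithms of Zbarsky [31] for self-avoiding walks and of Nederlof [24] for planar patterns, which count by inclusion–exclusion over sparse cuts and lose logarithmic factors in the exponent. We avoid this loss by selecting one shift that is sparse at all scales.

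Section 2 fixes the setting, and Section 3 presents the algorithm. Its convergence is analyzed in Section 4 and its cost in Section 5. Section 6 deals with finite precision, Section 7 with applications, and Section 8 with remaining questions. Graphs of polynomial growth are treated in the appendix.

## 2. Background

### 2.1. Spin systems

Let $G=(V,E)$ be a graph with $n$ vertices, and write $[q]=\{1,\dots,q\}$. Given non-negative weights $\lambda_v$ on $[q]$ and $A_{uv}$ on $[q]^2$, define

$$w(\sigma)=\prod_{v\in V}\lambda_v(\sigma_v)\prod_{uv\in E}A_{uv}(\sigma_u,\sigma_v),\qquad Z=\sum_{\sigma\in[q]^V}w(\sigma),\qquad \mu=w/Z .$$

Fix an integer $d\ge 2$. We consider two geometries.

* **Lattice case.** The set $V\subset\mathbb Z^d$ is given by coordinates of $O(\log n)$ bits, and every edge satisfies $\|u-v\|_\infty\le\rho$ for a fixed integer $\rho$. We put $\operatorname{dist}(u,v)=\lceil\|u-v\|_\infty/\rho\rceil$ and $C_g=(2\rho+1)^d$.
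* **Polynomial growth.** Here $\operatorname{dist}$ is the graph distance, and (2.1) below is assumed for a fixed integer $C_g$.

In both cases adjacent vertices are at distance one, and closed balls satisfy

$$|B(v,i)|\le C_g\,i^d,\qquad i\ge1.\tag{2.1}$$

**Assumption 1 (Weights).**

1.1. Every weight is a rational number of at most $\beta$ bits, and is either $0$ or in $[\kappa,1]$, for a constant $\kappa>0$.

1.2. For every $v$ and all spins $\sigma_u$ of its neighbours, some $c\in[q]$ satisfies $\lambda_v(c)\prod_{u:uv\in E}A_{uv}(\sigma_u,c)>0$.

The upper bound in Assumption 1.1 is a normalization. Assumption 1.2 is the usual permissiveness condition. It holds for positive weights, for the hard-core model, and for colourings with more colours than the maximum degree.

A *pinning* is any $\tau\in[q]^\Lambda$ with $\Lambda\subseteq V$. Let $Z^\tau$ be the sum, over all extensions of $\tau$, of the product of those weights that involve an unpinned vertex. Assigning spins greedily shows that $Z^\tau>0$. We denote the corresponding distribution by $\mu^\tau$ and its marginal on $T$ by $\mu^\tau_T$. For $v\notin\Lambda$ we have

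$$\mu_v^\tau(c)=g_v^\tau(c)\,\lambda_v(c)\prod_{u\in\Lambda:\,uv\in E}A_{uv}(\tau_u,c),\qquad g_v^\tau(c):=\frac{Z^{\tau\cup\{v\mapsto c\}}}{Z^\tau}>0.\tag{2.2}$$

### 2.2. Coupled independence samplers

Suppose that the target at level $\ell$ is proportional to $f_\ell Q$, where $Q$ is a probability distribution and $0<f_\ell\le1$. In the coupling of [21], one draws $\sigma\sim Q$ and a uniform $U\in[0,1]$. The chain at level $\ell$ then moves from its state $x_\ell$ to $\sigma$ if $U\le f_\ell(\sigma)/f_\ell(x_\ell)$.

On the event $U\le f_\ell(\sigma)$, the chain accepts whatever its state is. The probability of this event is $\mathbb E_Q f_\ell$, which is the normalizing constant of level $\ell$. The coupling therefore realizes all the normalizing constants as probabilities on a single space. We use a similar coupling with one uniform variable per vertex, as in the factorized Metropolis filter of [23].

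## 3. The multi-level algorithm

The construction depends on an integer $R\ge2$, to be fixed in Section 4. Set

$$\chi=C_gR^d,\qquad r=(\chi+2)R,\qquad D=C_g(2r)^d,\qquad \theta=\frac1{30D}.\tag{3.1}$$

Colour $V$ greedily with $\chi$ colours so that distinct vertices within distance $R$ receive different colours. Number the vertices $1,\dots,n$ in order of non-decreasing colour.

**The proposal.** Given $\sigma\in[q]^V$ and a vertex $v$, let $\tau(v,\sigma)$ pin each $u<v$ with $\operatorname{dist}(u,v)<R$ to $\sigma_u$, and each $u$ with $\operatorname{dist}(u,v)\ge R$ to the spin $1$. Define

$$Q(\sigma)=\prod_v\mu_v^{\tau(v,\sigma)}(\sigma_v),\qquad \tilde g_v(\sigma)=g_v^{\tau(v,\sigma)}(\sigma_v),\qquad F(\sigma)=\prod_v\tilde g_v(\sigma)^{-1}.$$

Then $Q$ is a probability distribution, since it draws the spins one after another. The neighbours of $v$ pinned by $\tau(v,\sigma)$ are exactly the earlier ones, so (2.2) gives $w=QF$.

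**The levels.** Let $\sigma^{[v]}$ agree with $\sigma$ on $\{1,\dots,v\}$ and equal $1$ elsewhere, and let $\mathbf 1=\sigma^{[0]}$. Put

$$a_v(\sigma)=\Big(1-\frac\theta2\Big)\frac{F(\sigma^{[v]})}{F(\sigma^{[v-1]})},\qquad Z_0=\Big(1-\frac\theta2\Big)^{-n}F(\mathbf 1).$$

The product of the $a_v$ telescopes, so

$$w(\sigma)=Z_0\,Q(\sigma)\prod_{v}a_v(\sigma).\tag{3.2}$$

In the ratio defining $a_v$, all factors $\tilde g_u$ with $\operatorname{dist}(u,v)\ge R$ cancel. Hence $a_v$ depends only on the spins in $B(v,2R)$. We will show that $1-\theta\le a_v\le1$.

Level $\ell$ has weight $Z_0Q\prod_{v\le\ell}a_v$ and total mass $Z_\ell$. Thus level $0$ is the proposal, and level $n$ is the target.

**The coupling.** Draw one proposal $\sigma\sim Q$ and independent uniform variables $U_v$, shared by all levels. We say that *test $v$ rejects* if $U_v>a_v(\sigma)$. Let $\mathcal E_\ell$ be the event that none of the tests $1,\dots,\ell$ rejects. As in Section 2.2,

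$$Z_\ell=Z_0\,\mathbb P(\mathcal E_\ell),\qquad Y_\ell=\log\big(1-\mathbb P(\text{test $\ell$ rejects}\mid\mathcal E_{\ell-1})\big).$$

Each term of (1.1) is therefore determined by the probability that two consecutive levels disagree.

We generate $\sigma$ from independent finite-valued *seeds* $\omega_v$. As $\sigma$ varies, $\mu_v^{\tau(v,\sigma)}$ takes at most $q^\chi$ values. Cut $[0,1]$ at the partial sums of all these distributions, and let $\omega_v$ be the interval containing a fresh uniform variable. By inversion, $\sigma_v$ is a function of $\omega_v$ and of the earlier spins within distance $R$. Those spins belong to vertices of strictly smaller colour, so $\sigma_v$ is determined by the seeds in $B(v,\chi R)$. Consequently,

$$b_v:=1-a_v(\sigma)\quad\text{is a function of the seeds in }B(v,r).\tag{3.3}$$

Let $H$ be the graph joining distinct vertices at distance at most $2r$. Its closed neighbourhoods have at most $D$ elements. Let $\varphi(T)=\mathbb E\prod_{v\in T}b_v$ be the probability that all tests in $T$ reject. By (3.3), $\varphi$ is multiplicative over the connected components of $T$ in $H$. Finally, define

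$$P_S(z)=\mathbb E\prod_{v\in S}(1-zb_v)=\sum_{T\subseteq S}(-z)^{|T|}\varphi(T),$$

so that $\mathbb P(\mathcal E_\ell)=P_{[\ell]}(1)$.

> **Algorithm 1 (Multi-level counting).** Input: a spin system and $\varepsilon\in(0,1)$.
>
> 1. Set $k=\lceil\log_2(2n/\varepsilon)\rceil$. Order the vertices, and tabulate the seed distributions and the functions $b_v$.
> 2. For $\ell=1,\dots,n$:
>    * set $W_\ell=[\ell]\cap B(\ell,2rk)$;
>    * compute $P_{W_\ell}$ and $P_{W_\ell\setminus\{\ell\}}$ modulo $z^{k+1}$, as described in Section 5;
>    * let $\widehat Y_\ell$ be the sum of the coefficients of $z,\dots,z^k$ in $\log\big(P_{W_\ell}/P_{W_\ell\setminus\{\ell\}}\big)$.
> 3. Return $\log Z_0+\sum_\ell\widehat Y_\ell$.

## 4. Convergence analysis of the multi-level algorithm

We now show that the truncation in Algorithm 1 has a geometrically small error. The only probabilistic hypothesis is the following.

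**Assumption 2 (Strong spatial mixing).** There are constants $C_s,\alpha>0$ such that, for all pinnings $\tau,\tau'$ of the same set $\Lambda$ and all $v\notin\Lambda$,

$$d_{\rm TV}(\mu_v^\tau,\mu_v^{\tau'})\le C_se^{-\alpha t},\qquad t=\operatorname{dist}\big(v,\{u:\tau_u\ne\tau'_u\}\big).$$

From now on, constants and $O(\cdot)$ terms may depend on $d,q,\rho,C_g,\kappa,C_s,\alpha$, which the algorithm is allowed to know.

**Theorem 4.1 (Decay of the truncation error).** *Suppose that Assumptions 1 and 2 hold. There is a constant $R$ such that*

1. *$1-\theta\le a_v(\sigma)\le1$ for all $v$ and $\sigma$;*
2. *$|Y_\ell-\widehat Y_\ell|\le2^{-k}$ for every level $\ell$ and every truncation order $k$.*

The proof is given at the end of the section, after four lemmas. The first transfers mixing from the marginals to the ratios $g_v^\tau$, which remain positive under hard constraints.

**Lemma 4.2 (Mixing of ratios).** *If $T$ is a set of unpinned vertices at distance at least $2$ from $v$, then*

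$$g_v^\tau(c)=\sum_{\eta\in[q]^T}\mu_T^\tau(\eta)\,g_v^{\tau\cup\eta}(c).\tag{4.1}$$

*Moreover, $|\log g_v^\tau(c)|=O(1)$, and there is a constant $C_1$ such that, in the notation of Assumption 2,*

$$|\log g_v^\tau(c)-\log g_v^{\tau'}(c)|\le C_1e^{-\alpha t}.\tag{4.2}$$

*Proof.* Let $h(\eta)$ be the product of the weights of the vertices in $T$ and of the edges inside $\Lambda\cup T$ that meet $T$. Then $\mu^\tau_T(\eta)=h(\eta)Z^{\tau\cup\eta}/Z^\tau$. Since no edge joins $v$ to $T$, we also have

$$Z^{\tau\cup\{v\mapsto c\}}=\sum_\eta h(\eta)Z^{\tau\cup\eta\cup\{v\mapsto c\}}.$$

Dividing by $Z^\tau$ gives (4.1).

Now let $T$ consist of all unpinned vertices at distance exactly $2$ from $v$. In $g_v^{\tau\cup\eta}(c)$, the sums over the vertices outside $B(v,2)$ cancel. What remains depends only on $c$, $\eta$ and the restriction of $\tau$ to $B(v,2)$. It is a ratio of two positive sums, each having at most $q^{C_g}$ terms, and each term is a product of at most $C_g^2$ weights. It therefore lies in $[C_0^{-1},C_0]$, where $C_0=q^{C_g}\kappa^{-C_g^2}$. By (4.1), so does $g_v^\tau(c)$. This proves the uniform bound, and also (4.2) for $t\le2$.

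For $t\ge3$, the function of $\eta$ averaged in (4.1) is the same for $\tau$ and $\tau'$. Couple the spins of $T$ one at a time, using Assumption 2 as long as they agree. This gives $d_{\rm TV}(\mu_T^\tau,\mu_T^{\tau'})\le|T|C_se^{-\alpha(t-2)}$. The left side of (4.2) is at most $C_0^2$ times this distance, and $|T|\le2^dC_g$. ∎

**Lemma 4.3 (Rejections are rare).** *For a sufficiently large constant $R$, we have $1-\theta\le a_v\le1$.*

*Proof.* Let $\sigma_{<v}$ be the restriction of $\sigma$ to the vertices before $v$, and put $g_v(\sigma)=g_v^{\sigma_{<v}}(\sigma_v)$. By telescoping, $\prod_vg_v(\sigma)=1/Z$ for every $\sigma$. Hence

$$\log F=\log Z+\sum_ve_v,\qquad e_v:=\log g_v-\log\tilde g_v .$$

Apply (4.1) to $\sigma_{<v}$, with $T$ the set of unpinned vertices at distance at least $R$ from $v$. Each pinning $\sigma_{<v}\cup\eta$ has the same domain as $\tau(v,\sigma)$, and differs from it only at distance at least $R$. Thus (4.2) gives $|e_v|\le C_1e^{-\alpha R}$.

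Suppose that $\sigma$ and $\sigma'$ differ only at $u$. If $\operatorname{dist}(u,v)<R$, then $|e_v(\sigma)-e_v(\sigma')|\le2C_1e^{-\alpha R}$. Otherwise $\tilde g_v$ is unchanged, and (4.2) bounds the difference by $C_1e^{-\alpha\operatorname{dist}(u,v)}$. Summing over $v$, we obtain

$$|\log F(\sigma)-\log F(\sigma')|\le\delta_R:=C_1C_g\Big(2R^de^{-\alpha R}+\sum_{i\ge R}i^de^{-\alpha i}\Big).$$

The quantity $\delta_R$ decays exponentially in $R$, while $1/\theta$ is a polynomial in $R$ by (3.1). Fix $R$ so that $e^{\delta_R}\le1+\theta/2$. Since $\sigma^{[v]}$ and $\sigma^{[v-1]}$ differ in at most one spin,

$$1-\theta\le\frac{1-\theta/2}{1+\theta/2}\le a_v\le(1-\theta/2)(1+\theta/2)\le1.\qquad∎$$

The next lemma shows that consecutive levels remain close for complex $z$. Its proof follows the inductive argument of Dobrushin [15].

**Lemma 4.4 (Comparison of consecutive levels).** *For $S\subset V$, $v\notin S$ and $|z|\le2$, we have $P_S(z)\ne0$ and*

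$$\Big|\frac{P_{S\cup\{v\}}(z)}{P_S(z)}-1\Big|\le\frac1{D+1}.$$

*Proof.* We argue by induction on $|S|$, noting that $P_\emptyset=1$. By the induction hypothesis, $P_{S'}(z)\neq0$ for every $S'\subseteq S$, and deleting one vertex from $S'$ multiplies $|P_{S'}(z)|$ by at most $1+1/D$.

Group the sets $T\ni v$ according to the component $\gamma$ of $v$ in $T$. Writing $N[\gamma]$ for its closed neighbourhood in $H$, we get

$$P_{S\cup\{v\}}-P_S=\sum_{\gamma}(-z)^{|\gamma|}\varphi(\gamma)\,P_{S\setminus N[\gamma]},$$

where $\gamma$ runs over the connected subsets of $S\cup\{v\}$ that contain $v$.

Lemma 4.3 gives $0\le\varphi(\gamma)\le\theta^{|\gamma|}$. Also, $|P_{S\setminus N[\gamma]}/P_S|\le(1+1/D)^{D|\gamma|}\le e^{|\gamma|}$. A graph of maximum degree at most $D$ has at most $(eD)^{m-1}$ connected sets of size $m$ containing a given vertex [11]. Therefore

$$\Big|\frac{P_{S\cup\{v\}}}{P_S}-1\Big|\le\sum_{m\ge1}(eD)^{m-1}(2e\theta)^m=\frac{2e\theta}{1-2e^2D\theta}\le\frac1{2D}\le\frac1{D+1}.\qquad∎$$

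**Lemma 4.5 (Locality).** *The power series $\log(P_{[\ell]}/P_{[\ell-1]})$ and $\log(P_{W_\ell}/P_{W_\ell\setminus\{\ell\}})$ agree modulo $z^{k+1}$.*

*Proof.* Put $\psi(T)=\sum_{S\subseteq T}(-1)^{|T\setminus S|}\log P_S$, so that $\log P_S=\sum_{T\subseteq S}\psi(T)$.

Suppose that $T$ splits into non-empty parts $T_1,T_2$ with no edge of $H$ between them. Then $\log P_S=\log P_{S\cap T_1}+\log P_{S\cap T_2}$ for $S\subseteq T$, and so $\psi(T)=0$.

Next, give each test its own variable $z_v$. Setting $z_v=0$ for any $v\in T$ makes the terms of $\psi(T)$ cancel in pairs. Hence $\psi(T)$ is divisible by $z^{|T|}$.

Modulo $z^{k+1}$, both series are therefore the sum of $\psi(T)$ over the connected sets $T\subseteq[\ell]$ with $\ell\in T$ and $|T|\le k$, since all these sets lie in $W_\ell$. ∎

*Proof of Theorem 4.1.* The first claim is Lemma 4.3. By Lemma 4.4, the principal logarithm of $P_{[\ell]}/P_{[\ell-1]}$ is analytic on $|z|\le2$ and bounded there by $\log2<1$. It vanishes at $0$ and equals $Y_\ell$ at $1$. By Cauchy's estimate, its $m$-th Taylor coefficient has modulus at most $2^{-m}$. Lemma 4.5 identifies $\widehat Y_\ell$ with the sum of the coefficients of orders $1$ to $k$, so the error is at most $\sum_{m>k}2^{-m}=2^{-k}$. ∎

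## 5. Cost analysis of the multi-level algorithm

Enumerating the connected sets in Lemma 4.5 would cost $e^{O(k)}$ per level, which is a power of $n/\varepsilon$. The main result of this section removes that power.

**Theorem 5.1 (Cost versus tolerance).** *Suppose that Assumptions 1 and 2 hold, and let $k=\lceil\log_2(2n/\varepsilon)\rceil$. Algorithm 1 deterministically computes $\log Z$ within $\varepsilon$ in time*

1. *$n\,\beta^{O(1)}\exp(O(k^{1-1/d}))$ in the lattice case;*
2. *$n\,\beta^{O(1)}\exp(O(k^{1-1/d}\log^dk))$ on graphs of polynomial growth.*

We use the Exponential Time Hypothesis (ETH) in the following form: satisfiability of 3-CNF formulas with $N$ clauses cannot be decided in time $2^{o(N)}$. This follows from the usual form by the sparsification lemma [19].

**Theorem 5.2 (Optimality).** *Let $d\ge2$ and assume ETH. For $q=4$, $\rho=1$ and suitable constants $\kappa,C_s,\alpha$, no deterministic algorithm computes $\log Z$ within $\varepsilon$ for all lattice systems satisfying Assumptions 1 and 2 in time $(n\beta)^{O(1)}\exp(o(k^{1-1/d}))$.*

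### 5.1. Proof of Theorem 5.1

We must compute $P_W$ modulo $z^{k+1}$ for a set $W$ contained in a ball of radius $2rk$. Each set of at most $k$ rejecting tests is sparse along some family of cuts, but the family depends on the set. We first select it in a way that counts every set exactly once.

Let $L=2^J$, and suppose that every $v\in W$ carries a list of at most $t$ *labels* from $\{0,\dots,L-1\}$, with repetitions allowed. For a *shift* $s\in\{0,\dots,L-1\}$ and $0\le j\le J$, let $N_j^s(T)$ be the total number of labels of tests in $T$ that are congruent to $s$ modulo $2^j$. Put

$$m_j=\lfloor tk2^{-j}\rfloor,\qquad \mathcal R=\mathbb Q[z,y_0,\dots,y_J]\big/\big(z^{k+1},y_0^{m_0+1},\dots,y_J^{m_J+1}\big).$$

In this ring of truncated polynomials, define

$$x_v^s=z\prod_{j=0}^Jy_j^{N_j^s(\{v\})},\qquad \Pi_s=\mathbb E\prod_{v\in W}(1-x_v^sb_v).$$

**Lemma 5.3 (Canonical shift).** *Write $s=\sum_{j<J}s_j2^j$ in binary. For $m\le k$, the coefficient of $z^m$ in $P_W$ is*

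$$\sum_{s=0}^{L-1}\ \sum_{N}\ \big[z^my_0^{N_0}\cdots y_J^{N_J}\big]\,\Pi_s,$$

*where the inner sum is over the integer vectors with $0\le N_j\le m_j$ and*

$$2N_{j+1}\le N_j-s_j,\qquad 0\le j<J.\tag{5.1}$$

*Proof.* The indicated coefficient of $\Pi_s$ is the sum of $(-1)^m\varphi(T)$ over the sets $T$ with $|T|=m$ and $N^s_j(T)=N_j$ for all $j$. It suffices to show that each $T$ of size $m$ contributes for exactly one shift.

Suppose that $s_0,\dots,s_{j-1}$ have been chosen. The corresponding residue class modulo $2^j$ splits into two classes modulo $2^{j+1}$. Let them contain $u_0$ and $u_1$ labels of $T$. For $s_j=0$, condition (5.1) reads $u_0\le u_1$. For $s_j=1$, it reads $u_1<u_0$. Exactly one of these holds, so exactly one shift satisfies (5.1).

For this shift, $N_j^s(T)\le2^{-j}N_0^s(T)\le tk2^{-j}$. Hence the monomial of $T$ survives the truncation. ∎

The canonical shift is sparse at every scale. The next estimate converts this into a bound that does not depend on the scale.

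**Lemma 5.4 (Number of boundary states).** *Fix a constant $c$. For every $j\ge0$, there are $\exp(O(k^{1-1/d}))$ ways to select at most $ck2^{-j}$ objects out of at most $c2^{j(d-1)}$, and to give each selected object one of at most $c$ values.*

*Proof.* For $0<x\le1$, the binomial theorem bounds this number by $x^{-ck2^{-j}}(1+cx)^{c2^{j(d-1)}}$. With $u=2^j/k^{1/d}$, its logarithm is at most

$$k^{1-1/d}\big(cu^{-1}\log(1/x)+c^2xu^{d-1}\big).$$

Take $x=\min\{1,u^{1-d}\}$. The bracket is then at most $c(d-1)+c^2$. ∎

**Lemma 5.5 (Evaluation on the lattice).** *In the lattice case, $P_W$ can be computed modulo $z^{k+1}$ with $\exp(O(k^{1-1/d}))$ rational operations.*

*Proof.* *Coarse geometry.* Put $h=2\rho r$. Assign the seed of a vertex $u$ to the unit *cell* $\lfloor u/h\rfloor+[0,1]^d$, with floors taken coordinatewise. The *value* of a cell is the list of its seeds. Different cells have independent values, and each has $O(1)$ possible values.

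Place test $v$ at the integer point $\pi(v)$ with coordinates $\lfloor(v_i+\rho r)/h\rfloor$. Each point carries at most $h^d$ tests. By (3.3), $b_v$ depends only on the $2^d$ cells having $\pi(v)$ as a corner.

After translating cells and points, we have $\pi(W)\subset\{1,\dots,L-1\}^d$ for some $L=2^J=O(k)$. Take the $d$ coordinates of $\pi(v)$ as the labels of $v$, so that $t=d$. The ring $\mathcal R$ has dimension $e^{O(\log^2k)}$. By Lemma 5.3, it is enough to compute each $\Pi_s$ with $\exp(O(k^{1-1/d}))$ ring operations.

*Tables.* Fix $s$. The cube $[s-L,s+L]^d$ contains $\pi(W)$ in its interior. Bisect it recursively in all coordinates, down to the cells. For $j\le J$, each face of a cube of side $2^j$ lies in a hyperplane on which one coordinate is congruent to $s$ modulo $2^j$. Set

$$p_j=2^d\sum_{i=j}^Jm_i=O(k2^{-j}),\qquad p_{J+1}=0.$$

A *state* of a cube $K$ of side $2^j$ is an assignment $\xi$ of values to at most $p_j$ cells of $K$, all of which touch $\partial K$. Let $I(K)$ be the set of tests of $W$ placed in the interior of $K$. These tests read only cells of $K$. We tabulate

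$$\Phi_K(\xi)=\mathbb E\Big[\mathbf 1_{\{\text{the cells agree with }\xi\}}\prod_{v\in I(K)}(1-x_v^sb_v)\Big]\in\mathcal R .$$

For a single cell, $I(K)$ is empty and $\Phi_K(\xi)$ is a known probability. For the largest cube, $\Phi_K(\emptyset)=\Pi_s$.

*Recursion.* Let $K$ have side $2^{j+1}$ and children $K_1,\dots,K_{2^d}$, and put $X=I(K)\setminus\bigcup_iI(K_i)$. The tests in $X$ lie on the bisecting hyperplanes. Hence $|X|=O(2^{j(d-1)})$, and $y_j$ divides $x_v^s$ for each $v\in X$. When the product over $X$ is expanded in $\mathcal R$, only subsets of size at most $m_j$ survive. Since the children have disjoint sets of cells, independence gives

$$\Phi_K(\xi)=\sum_{\substack{T\subseteq X\\|T|\le m_j}}\ \sum_\zeta\ \prod_{v\in T}\big(-x_v^sb_v(\zeta)\big)\prod_{i=1}^{2^d}\Phi_{K_i}\big((\xi\cup\zeta)|_{K_i}\big).\tag{5.2}$$

Here $\zeta$ runs over the assignments to the cells with a corner in $\pi(T)$ that agree with $\xi$ on common cells.

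Each argument on the right of (5.2) is a state of $K_i$. Indeed, it assigns at most $p_{j+1}+2^dm_j=p_j$ cells. Each of them touches $\partial K$ or a bisecting hyperplane, and hence touches $\partial K_i$.

By Lemma 5.4, every table has $\exp(O(k^{1-1/d}))$ entries, and every sum (5.2) has $\exp(O(k^{1-1/d}))$ terms. There are $O(k^d)$ cubes, which proves the claim. ∎

*Proof of Theorem 5.1.* By (1.1) and Theorem 4.1, the total truncation error is at most $n2^{-k}\le\varepsilon/2$. Each of the $n$ levels requires two evaluations, whose arithmetic cost is bounded by Lemma 5.5 in the lattice case and by Lemma A.1 in general. Section 6 shows that the remaining steps and the bit arithmetic add only a factor $(k\beta)^{O(1)}$, with rounding error at most $\varepsilon/2$. ∎

### 5.2. Proof of Theorem 5.2

We route a formula through a box, as in the geometric lower bounds of [9], and then extrapolate from high temperature.

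Take a 3-CNF formula with $N$ clauses, and let $L=\lceil(3N)^{1/(d-1)}\rceil$. Consider two placements of its literal occurrences along a Hamiltonian path of the grid $[L]^{d-1}$. In the first, the occurrences of each variable are consecutive. In the second, those of each clause are consecutive. Every permutation of this grid is a product of at most $(2d-3)L$ rounds of disjoint swaps of neighbours, and these rounds can be found in polynomial time [1]. Choose rounds that take the first placement to the second.

Stack one copy of the grid for each round, and add a bottom and a top copy. This is a box with $n=O(L^d)$ sites. Each site holds an input bit and an output bit, subject to the following constraints.

* Each input above the bottom layer equals the output directly below it.
* In the bottom layer, consecutive occurrences of a variable have equal outputs.
* In an intermediate layer, each swapped site outputs the input of its partner. Every other site outputs its own input.
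* In the top layer, the outputs along each clause record the running disjunction of its literals, evaluated on the inputs. The last output of each clause equals $1$.

Each constraint involves one site or one nearest-neighbour edge, and we merge constraints with the same support. There are then at most $m:=(d+1)n$ of them. They can all be satisfied exactly when the formula is satisfiable.

Give weight $x$ to a violated constraint and weight $1$ to a satisfied one. The partition function $Z(x)$ is a polynomial of degree at most $m$, and $Z(0)$ counts the satisfying configurations.

Let $\kappa=1-1/(16d^2)$ and $x\in[\kappa,1]$. Whatever the neighbouring spins are, the conditional law at $v$ is at least $x^{2d}$ times the normalization of $\lambda_v$. Any two such laws therefore differ by at most $1-x^{2d}\le1/(8d)$ in total variation.

By disagreement percolation [10], the distance in Assumption 2 is at most the probability that site percolation of density $1/(8d)$ on the unpinned vertices joins $v$ to a neighbour of the disagreement set. This requires an open path of $t$ vertices starting at $v$, so the probability is at most $(2d)^{t-1}(8d)^{-t}\le4^{-t}$. Both assumptions thus hold uniformly for rational $x\in[\kappa,1]$.

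Now take the nodes $x_i=1-i(1-\kappa)/m$ for $0\le i\le m$, which have $O(\log n)$ bits. Lagrange interpolation gives $Z(0)=\sum_ic_iZ(x_i)$, where

$$\sum_i|c_i|\le\Big(\frac m{1-\kappa}\Big)^m\sum_i\frac1{i!\,(m-i)!}\le(32ed^2)^m .$$

Since $Z(x_i)\le4^n$, approximations of the $\log Z(x_i)$ within $\varepsilon=2^{-Cn}$ determine the integer $Z(0)$, for a sufficiently large constant $C$. In these calls $k=\Theta(n)$, so $k^{1-1/d}=O(N)$. The supposed algorithm would decide satisfiability in time $2^{o(N)}$, contrary to ETH. ∎

## 6. Implementation

Balls are found by breadth-first search or by looking up coordinates. Since $\log n\le k$, the colouring, the local tables and the sets $W_\ell$ take time $n(k\beta)^{O(1)}$.

Each seed probability, and each value of $b_v$ or $\tilde g_v$, is obtained from $O(1)$ input weights by $O(1)$ rational operations. It therefore has $O(\beta)$ bits. One evaluation of $P_W$ involves $O(k^d)$ such table entries, and every product that it forms uses each entry at most once. All coefficients thus have a common denominator of $O(k^d\beta)$ bits, and modulus at most $2^{|W|}$. Exact arithmetic, including the truncated formal logarithm, costs $(k\beta)^{O(1)}$ per operation.

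Finally,

$$\log Z_0=-\sum_v\log\big((1-\theta/2)\,\tilde g_v(\mathbf 1)\big).$$

We round each of these $n$ logarithms, and each $\widehat Y_\ell$, to a dyadic number within $\varepsilon/(4n)$ before adding them. The total rounding error is at most $\varepsilon/2$.

## 7. Applications

### 7.1. Marginals and free energy

For local and intensive quantities, the factor $n$ disappears.

**Corollary 7.1.** *In the lattice case, each of the following can be computed deterministically within $2^{-k}$ in time $\beta^{O(1)}\exp(O(k^{1-1/d}))$:*

1. *a marginal $\mu_v(c)$ of a system satisfying Assumptions 1 and 2, given access to the weights around $v$;*
2. *the free energy $\lim n^{-1}\log Z$ along growing cubes, for a fixed periodic system whose restrictions to cubes satisfy both assumptions with uniform constants.*

*Proof.* For the first claim, pin all vertices outside a ball of radius $O(k)$ around $v$ to the spin $1$. Since $\mu_v$ is an average over pinnings of these vertices, Assumption 2 shows that this changes it by at most $2^{-k-1}$. By (2.2), the new marginal is a known multiple of a ratio of two partition functions on $O(k^d)$ vertices. After the pinned neighbours are absorbed into the vertex weights, both systems satisfy our assumptions with $\kappa^{C_g}$ in place of $\kappa$. Theorem 5.1 applies to them.

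For the second claim, colour the vertices by their residues modulo $\rho R+1$, and order each colour class lexicographically. This uses at most $\chi$ colours, and it makes the construction periodic. With truncation order $k+1$, vertex $v$ contributes

$$\widehat Y_v-\log\big((1-\theta/2)\,\tilde g_v(\mathbf 1)\big)$$

to the output. This quantity is $O(1)$ and is determined within distance $O(k)$ of $v$. It is therefore periodic outside a boundary layer of width $O(k)$. By Theorem 4.1, its average over one interior period is within $2^{-k-1}$ of every limit point of $n^{-1}\log Z$. In particular, the limit exists. Computing this average requires $O(1)$ applications of Lemma 5.5. ∎

### 7.2. Examples

Assumption 2 is known for the following models, whose weights we take to be rational.

* The hard-core model on $\mathbb Z^d$ with activity below $(2d-1)^{2d-1}/(2d-2)^{2d}$ [30]. This includes activity $1$ on $\mathbb Z^2$.
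* The monomer–dimer model on $\mathbb Z^d$ at any fixed activity [8]. It is the hard-core model on the line graph, which falls under the lattice case with $\rho=2$.
* The ferromagnetic Ising model on $\mathbb Z^d$ at any fixed temperature above the critical one, with arbitrary bounded external fields [14].

In the first two examples, any pinning amounts to deleting vertices, and the cited bounds hold for all induced subgraphs. They therefore cover pinnings that violate the constraints as well.

For all three models, Theorem 5.1 gives deterministic approximate counting in time $n(n/\varepsilon)^{o(1)}$. Corollary 7.1 gives the hard-square entropy within $2^{-k}$ in time $2^{O(\sqrt k)}$, and the three-dimensional monomer–dimer constant in time $2^{O(k^{2/3})}$. The bounds of [18, 27] are $2^{O(k)}$. Corner transfer matrices [7] converge very quickly for hard squares in practice, but we know of no comparable proved bound for them.

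## 8. Conclusions and future outlook

We have shown that strong spatial mixing allows deterministic approximate counting in almost linear time on every graph class of polynomial growth. On $\mathbb Z^d$, assuming ETH, the worst-case dependence on the tolerance is $\exp(\Theta(\log^{1-1/d}(1/\varepsilon)))$.

Several questions remain. Theorem 5.2 concerns very small tolerances, so it does not exclude a cost $n(\log n)^{O(1)}$ for fixed $\varepsilon$. It also uses inhomogeneous weights, so the free energy of a fixed periodic model may be easier to compute. Our arguments rely on polynomial growth, and do not cover general planar or bounded-degree graphs. Finally, the constants produced by the construction are very large, and a practical version would need a more economical proposal.

## Appendix A. Evaluation on graphs of polynomial growth

We replace the hyperplanes of Lemma 5.5 by cuts obtained from ball growing, as in [20].

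**Lemma A.1.** *On a graph satisfying (2.1), $P_W$ can be computed modulo $z^{k+1}$ with $\exp(O(k^{1-1/d}\log^dk))$ rational operations.*

*Proof.* In this proof, distances and balls refer to the subgraph of $H$ induced by $W$. Thus $|W|=O(k^d)$, and a ball of radius $i\ge1$ has at most $Di^d$ tests.

*Ball growing.* Fix $S\subseteq W$, an integer $h\ge1$ and a number $\Gamma>1$, and start with $S'=S$. Pick $u\in S'$ and the least $i\ge0$ such that

$$|S'\cap B(u,(i+1)h)|\le\Gamma\,|S'\cap B(u,ih)|.$$

Call $S'\cap B(u,ih)$ a *piece*, delete the larger ball from $S'$, and repeat until $S'$ is empty. Minimality gives $i\le\log_\Gamma|S|$. Distinct pieces are at distance greater than $h$, and together they contain at least $|S|/\Gamma$ tests.

*Small sets.* We claim that, with any set of seeds held fixed, the expectation of a product of $N$ factors $1-x_v^sb_v$ can be computed in $\exp(O(N^{1-1/d}\log N))$ ring operations. For bounded $N$, enumerate the seeds. Otherwise, grow balls with

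$$h=1,\qquad i_0=\lfloor(N/(2D))^{1/d}\rfloor,\qquad \Gamma=N^{1/i_0}.$$

Every piece has at most $N/2$ tests, and at most $N(1-1/\Gamma)=O(N^{1-1/d}\log N)$ tests lie in no piece. Enumerate the seeds read by the latter. Given these seeds, the pieces are independent, and we treat each of them recursively. The logarithms of the costs at successive depths form a geometrically decreasing series, which proves the claim.

*Labels.* Let $L=2^J$ satisfy $k^{1/d}\le L<2k^{1/d}$. Grow balls in $W$ with $h=2L$ and $\Gamma=2$, and repeat on the tests not yet in a piece. After $t=O(\log k)$ rounds, every test lies in a piece.

In each round, give the label $i-1$ to every test at distance $i\in\{1,\dots,L\}$ from a piece of that round. The pieces of one round are more than $2L$ apart, so each test receives at most $t$ labels. The ring $\mathcal R$ again has dimension $e^{O(\log^2k)}$.

Fix $s$, and delete the tests carrying the label $s$. Each remaining component meets some piece, and contains no test at distance exactly $s+1$ from it. It therefore stays within distance $s$ of that piece, and so has $O((L\log k)^d)$ tests.

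*Evaluation.* For each deleted test, $y_J$ divides $x_v^s$. When their product is expanded, only subsets of size at most $m_J=O(k^{1-1/d}\log k)$ survive. Enumerating these subsets and the seeds that they read gives $\exp(O(k^{1-1/d}\log^2k))$ terms.

In each term the remaining components are independent. By the claim, each of them costs

$$\exp\big(O((L\log k)^{d-1}\log k)\big)=\exp\big(O(k^{1-1/d}\log^dk)\big).$$

This computes $\Pi_s$, and Lemma 5.3 completes the proof. ∎
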